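\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The free energy of the Inozemtsev spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the free energy of the spin-$\frac12$ chain with exchange interaction $1/\sinh^2$, for both signs of the coupling, at every temperature and in every magnetic field. It is given by thermodynamic Bethe ansatz equations, which so far rested on the asymptotic Bethe ansatz and the string hypothesis. As a consequence we obtain the ground state energy of the antiferromagnet. The proof starts from a duality between the positions and the momenta of the magnons, which gives an inversion formula on a contour where no bound states occur.
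\end{abstract}

\maketitle

\section{Introduction.}

In the Inozemtsev chain \cite{I1} any two spins are coupled by an isotropic exchange interaction, proportional to the inverse square of the hyperbolic sine of their distance. The Heisenberg chain and the Haldane-Shastry chain are its two limiting cases. Its wave functions on the infinite line were found in \cite{I2}, and commuting Hamiltonians for its periodic version in \cite{C2}. We refer to \cite{KL} for an account of the model. In this paper we compute its free energy.

Predictions for the answer have been available for some time. Dittrich and Inozemtsev \cite{DI} calculated the ground state energy of the antiferromagnet from the asymptotic Bethe ansatz. Klabbers \cite{Kl} derived thermodynamic Bethe ansatz (TBA) equations for the ferromagnet, in the manner of Takahashi \cite{T} and Gaudin \cite{G}, and tested them numerically. Both derivations use at positive density a form of the wave function which is only valid when the magnons are far apart. The second one also uses the string hypothesis. This hypothesis is especially delicate here, because the rapidity is not an injective function of the complex momentum, and many additional strings have to be discarded. Rigorous work such as \cite{GGKS}, on the nearest neighbour chain at high temperature, starts from a quantum transfer matrix built from an $R$-matrix, and does not apply to the present model.

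Our main result is that the TBA equations, with one string for each length and each real centre, have a unique solution, and that this solution gives the exact free energy. There is no restriction on the temperature, on the range of the interaction, or on its sign. We make no assertion about the position of individual Bethe roots at positive density.

The starting point is the method by which Koelink and Stokman \cite{KS} invert the Askey-Wilson function transform. Their kernel solves a $q$-difference equation in the spectral variable as well as in the geometric one. Completeness is then an orthogonality relation for the dual equation. It is proved by shifting a contour, it is normalized by the asymptotically free form of the kernel, and spectral theory is not needed. Inozemtsev's wave functions have a duality of the same kind, with the sites of the chain as the $q$-line. Since self-adjointness plays no role in the argument, we can place the momenta on a circle other than the unit circle. On a suitable circle the two-magnon scattering amplitude has no poles, and the scattering states alone are complete. This is what removes the string hypothesis.

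From the inversion formula we obtain all virial coefficients, and we identify them with those of the TBA. To reach all densities and temperatures we show that both sides are real analytic. That the asymptotic Bethe ansatz should be justified along these lines is an idea of Sutherland \cite{S}. Analyticity is known for interactions of finite range \cite{A}, but the extension of that method to exponential tails \cite{PP} needs the temperature to lie above a threshold. We therefore give a separate proof, which uses only the exponential decay of the pair interaction.

The paper is arranged as follows. In \S 2 we introduce the chain and its rapidity function, and in \S 3 the wave functions and their duality. The TBA equations and the main theorem are in \S 4. The other sections contain the proof. We derive the inversion formula in \S 5, and use it in \S 6 to compute the partition function of finitely many magnons on a ring. In \S 7 the virial series is summed and compared with the TBA. Analyticity is the subject of \S 8, and \S 9 puts the pieces together.

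{\it Notations and conventions:} We fix $\tau>0$ and put $q=e^{-\tau}$. We write $\theta(z)=\prod_{j\geq 0}(1-q^jz)(1-q^{j+1}/z)$. For vectors we write $\lambda_{ab}=\lambda_a-\lambda_b$, $z^n=\prod_a z_a^{n_a}$ and $|n|=\sum_an_a$, and $e_a$ is the $a$th unit vector. A star between functions or measures denotes convolution on $\mathbb R$.

\section{The Inozemtsev chain.}

Put $V(t)=1/(4\sinh^2(t/2))$ and $h(k)=V(\tau k)=q^k/(1-q^k)^2$. The Hamiltonian of the chain of length $L$ acts on $(\mathbb C^2)^{\otimes L}$ by
\[
H_L=\sum_{1\leq j<k\leq L}h(k-j)(1-P_{jk}),
\]
where $P_{jk}$ interchanges two tensor factors. Let $\mathcal N$ be the number of down spins, or magnons.

\begin{Def}
For $\beta\in\mathbb R$ and $y>0$ the pressure is
\[
\mathcal P(\beta,y)=\lim_{L\to\infty}\frac1L\log\Tr\bigl(y^{\mathcal N}e^{-\beta H_L}\bigr).
\]
\end{Def}

The free energy per site is $-\mathcal P/|\beta|$. It refers to the ferromagnet $H_L$ if $\beta>0$ and to the antiferromagnet $-H_L$ if $\beta<0$, while $y$ encodes the magnetic field. Reversing all spins gives $\mathcal P(\beta,y)=\log y+\mathcal P(\beta,1/y)$.

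For Hermitian matrices one has $|\log\Tr e^X-\log\Tr e^Y|\leq\|X-Y\|$. Since $\sum kh(k)<\infty$, the logarithm of the trace is additive in $L$ up to a bounded error. So the limit exists and is continuous, and it does not depend on the boundary conditions. In particular $\mathcal P$ is also the pressure of Inozemtsev's periodic elliptic chain, in which $h(k)$ is replaced by $\sum_jh(k+jL)$.

A state of $M$ magnons on the infinite chain is a symmetric function $f(n)$ of $M$ distinct integers. We identify $n$ with a subset of $\mathbb Z$. The Hamiltonian acts by
\[
(Hf)(n)=\sum_{a=1}^M\sum_{m\notin n}h(m-n_a)\bigl(f(n)-f(n^{a\to m})\bigr),
\]
where $n^{a\to m}$ is $n$ with $n_a$ replaced by $m$. The dispersion relation and the rapidity are
\[
\varepsilon(z)=\sum_{k\neq0}h(k)(1-z^k)\quad(q<|z|<q^{-1}),\qquad
\lambda(z)=\frac{z\theta'(z)}{\theta(z)}-\frac12 .
\]
We have $\lambda(z/q)=\lambda(z)+1$ and $\lambda(1/z)=-\lambda(z)$, and $\lambda$ has simple poles on $q^{\mathbb Z}$. We put $\omega(z)=z\lambda'(z)$. The Laurent series of $\lambda$ on $1<|z|<q^{-1}$ gives
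\begin{equation}\label{s}
\lambda(q^{\mp1/2}e^{-ip})=\pm\tfrac12+is(p),\qquad s(p)=\sum_{k\geq1}\frac{\sin kp}{\sinh(\tau k/2)}\qquad(p\in\mathbb R).
\end{equation}
Let $S$ be the segment $is(\mathbb R)$. The first part of the next lemma is essentially \cite[App.~B]{Kl}.

\begin{lem}\label{conformal}
\textup{(i)} The rapidity maps $\mathbb A=\{q^{1/2}<|z|<q^{-1/2}\}$ biholomorphically onto the complement of the two slits $S\pm\frac12$ in the Riemann sphere. The part $|z|>1$ corresponds to the right half plane.

\textup{(ii)} On $\mathbb U=\{z : 1<|z|<q^{-1},\ 0<\Re\lambda(z)<1\}$ it is a branched double cover of the strip $0<\Re\lambda<1$.
\end{lem}
\begin{proof}
By \eqref{s} the images of the two boundary circles of $\mathbb A$ do not wind around any point off the slits. Such a value is therefore taken once in $\mathbb A$, as is the value $\infty$. If a value on a slit were taken in $\mathbb A$, then some nearby values would be taken both there and near the boundary, which is impossible. The unit circle is mapped onto $i\mathbb R\cup\{\infty\}$. This proves (i). The map in (ii) is proper, since on $|z|=1$ and $|z|=q^{-1}$ the rapidity is infinite or has real part $0$ or $1$. By (i) and $\lambda(z/q)=\lambda(z)+1$, a point of the strip off $S+\frac12$ has one preimage on each side of $|z|=q^{-1/2}$.
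\end{proof}

We write $z\mapsto z'$ for the holomorphic involution of $\mathbb U$ which interchanges the sheets. Its fixed points are the zeros of $\omega$ in $\mathbb U$, and these zeros are simple.

We fix $r\in(1,q^{-1/2})$ so close to $q^{-1/2}$ that $|\Re\lambda(z)-\frac12|<\frac14$ for $r\leq|z|\leq q^{-1/2}$. The image of the counterclockwise circle $|z|=r$ is a Jordan curve which runs clockwise around $S+\frac12$.

\section{The magnon wave functions.}

We recall the Baker-Akhiezer function of the hyperbolic Calogero-Moser system at the first nontrivial integer coupling. The following is due to Chalykh, Veselov and Styrkas \cite{CV}, \cite{VSC}, with \eqref{dualeq} due to Chalykh \cite{C}.

\begin{prop}\label{BA}
Let $x\in\mathbb C^M$ be such that the $X_a=e^{x_a}$ are distinct. There is a unique polynomial $\chi(x,\lambda)$ in $\lambda\in\mathbb C^M$ with highest homogeneous part $\prod_{a<b}\lambda_{ab}$ such that
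\begin{equation}\label{Q}
X_a\chi(x,\lambda+e_a)=X_b\chi(x,\lambda+e_b)\qquad\text{whenever }\lambda_a=\lambda_b.
\end{equation}
The function $\psi(x,\lambda)=e^{\lambda\cdot x}\chi(x,\lambda)$ satisfies
\begin{align}
\Bigl(\sum_a\partial_{x_a}^2-4\sum_{a<b}V(x_a-x_b)\Bigr)\psi&=\Bigl(\sum_a\lambda_a^2\Bigr)\psi,\label{CM}\\
\sum_a\prod_{b\neq a}\Bigl(1-\frac1{\lambda_{ab}}\Bigr)\psi(x,\lambda+e_a)&=\Bigl(\sum_aX_a\Bigr)\psi(x,\lambda).\label{dualeq}
\end{align}
\end{prop}

For example $\chi=\lambda_{12}-\coth\frac12(x_1-x_2)$ if $M=2$. Uniqueness gives $\chi(wx,w\lambda)=\sgn(w)\chi(x,\lambda)$ for permutations $w$.

\begin{lem}\label{chi}
\textup{(i)} The degree of $\chi$ in each $\lambda_a$ is at most $M-1$.

\textup{(ii)} The coefficients of $\chi$ are rational in $X$. They are bounded on sets on which all $c_{ab}=X_a/(X_a-X_b)$ are bounded, in particular on the points $x=\tau n$.

\textup{(iii)} Split $n=(n^1,n^2)$ and $\lambda=(\lambda^1,\lambda^2)$ after the $k$th entry. If $n^1$ lies to the left of $n^2$ at distance $D$, then coefficientwise
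\[
\chi(\tau n,\lambda)=\chi(\tau n^1,\lambda^1)\chi(\tau n^2,\lambda^2)\prod_{a\leq k<b}(\lambda_{ab}+1)+\mathcal O(q^D).
\]
If $n^1$ lies to the right of $n^2$, the same holds with $\lambda_{ab}-1$.

\textup{(iv)} The poles of $\chi$ along $X_a=X_b$ are at most simple. If $s_{ab}$ is the transposition, then $\psi(x,\lambda)-\psi(x,s_{ab}\lambda)$ vanishes to second order along $x_a=x_b$.
\end{lem}
\begin{proof}
Write \eqref{Q} as $R_c\chi=0$, where $R_cf$ is the collection of the restrictions of $c_{ab}f(\lambda+e_a)-(c_{ab}-1)f(\lambda+e_b)$ to $\lambda_a=\lambda_b$, for $a<b$. For arbitrary complex $c_{ab}$, the equation $R_cf=0$ forces the highest part of $f$ to vanish on all these hyperplanes. So $R_c$ is injective on polynomials of degree less than $\binom M2$, uniformly for bounded $c$. This gives (ii).

The coefficient of the highest power of $\lambda_a$ in $\chi$ satisfies \eqref{Q} in the other variables. Its degree is thus at least $\binom{M-1}2$, which gives (i).

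The product in (iii) has the same highest part as $\chi$. It is annihilated by $R_{c^0}$, where $c^0$ arises from $c$ on replacing $c_{ab}$ for $a\leq k<b$ by $0$ in the first case and by $1$ in the second. Since $c-c^0=\mathcal O(q^D)$, (iii) follows.

The even and odd parts of $\psi$ in $t=x_a-x_b$ both solve \eqref{CM}. A leading power $t^j$ must satisfy $j(j-1)=2$. Hence the odd part is $\mathcal O(t^{-1})$ and the even part is $\mathcal O(t^2)$. The difference in (iv) is twice the even part.
\end{proof}

\begin{Def}
For $z\in(\mathbb C^*\setminus q^{\mathbb Z})^M$ and $\lambda_a=\lambda(z_a)$, the magnon wave function is
\[
\Psi_z(n)=\sum_{w\in S_M}\sgn(w)\,(wz)^n\chi(\tau n,w\lambda).
\]
\end{Def}

It is symmetric in $n$ and antisymmetric in $z$. Replacing $z_a$ by $z_a/q$ raises $\lambda_a$ by one and multiplies $z^n$ by $q^{-n_a}=X_a$. So \eqref{dualeq} and \eqref{Q} turn into the duality relations
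\begin{gather}
\sum_a\prod_{b\neq a}\Bigl(1-\frac1{\lambda_{ab}}\Bigr)\Psi_{(\ldots,z_a/q,\ldots)}(n)=\Bigl(\sum_aq^{-n_a}\Bigr)\Psi_z(n),\label{duality}\\
\Psi_{(z_1/q,z_2,z_3,\ldots)}=\Psi_{(z_1,z_2/q,z_3,\ldots)}\qquad\text{if }\lambda(z_1)=\lambda(z_2).\label{glue}
\end{gather}
The next result is Inozemtsev's \cite{I2}. We include a proof in our normalization.

\begin{prop}\label{eigen}
If $q<|z_a|<q^{-1}$ and $z_a\neq1$, then $H\Psi_z=E(z)\Psi_z$ with $E(z)=\sum_a\varepsilon(z_a)$. Furthermore
\begin{equation}\label{eps}
\varepsilon(z)=\tfrac12\bigl(\lambda(z)^2+\omega(z)\bigr)+\mathrm{const}.
\end{equation}
\end{prop}
\begin{proof}
For a scalar $z$ let $k_z(t)$ be the multiple of $\theta(ze^t)/\theta(e^t)$ with residue one at $t=0$. Then $k_z(t+\tau)=zk_z(t)$. As $e^{-t/2}\theta(e^t)$ is odd,
\[
k_z(t)=e^{\lambda(z)t}\bigl(t^{-1}+(\tfrac12\omega(z)+\mathrm{const})\,t+\mathcal O(t^2)\bigr).
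\]
Let $R$ be a rational function of $e^t$ which vanishes as $\Re t\to\pm\infty$ and has poles only at points $\tau n_b$. The residue theorem on $\mathbb C/2\pi i\mathbb Z$ gives
\begin{equation}\label{sum}
\sum_{m\notin n}z^mR(\tau m)=-\sum_bz^{n_b}\,\underset{t=0}{\mathrm{Res}}\,R(\tau n_b+t)k_z(t).
\end{equation}
Taking $R=V$ gives \eqref{eps}. Put $\hat h(z)=\sum_{k\neq0}h(k)z^k$.

We apply \eqref{sum} to each term of $\sum_mh(m-n_a)\Psi_z(n^{a\to m})$, as lemma \ref{chi}(ii) permits. At $\tau n_b$ with $b\neq a$ the pole of $R$ is simple, so $k_z(t)$ may be replaced by $e^{\lambda(z)t}/t$. The terms $w$ and $s_{ab}w$ then carry the same monomial in $z$, and their residues cancel by lemma \ref{chi}(iv). The pole at $\tau n_a$ contributes, for $w=1$,
\[
z^n\Bigl(\hat h(z_a)-\tfrac12\bigl((\partial_{x_a}+\lambda_a)^2-\lambda_a^2\bigr)\Bigr)\chi,
\]
and similarly for the other $w$. Summing over $a$ and using \eqref{CM}, we obtain
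\[
\sum_a\sum_{m\notin n}h(m-n_a)\Psi_z(n^{a\to m})=\Bigl(\sum_a\hat h(z_a)-2\sum_{a<b}h(n_a-n_b)\Bigr)\Psi_z(n).
\]
The diagonal part of $H$ is $M\hat h(1)-2\sum_{a<b}h(n_a-n_b)$, and the result follows.
\end{proof}

\section{The thermodynamic Bethe ansatz.}

The TBA equations involve two positive measures with compact support in $\mathbb R$. We define them by
\[
\int f\,d\rho=\frac1{2\pi}\int_0^{2\pi}f(s(p))\,dp,\qquad
\int f\,d\sigma=\frac1{4\pi}\int_0^{2\pi}f(s(p))\,s'(p)^2\,dp .
\]

\begin{lem}\label{cauchy}
Put $\mathsf e(v)=-\int(v-ix)^{-1}d\sigma(x)$ for $v\notin S$. Then $\mathsf e$ is bounded, and $\varepsilon(z)=\mathsf e(\lambda(z)-\frac12)-\mathsf e(\lambda(z)+\frac12)$ for $z\in\mathbb A$.
\end{lem}
\begin{proof}
By lemma \ref{conformal} and $\varepsilon(1)=0$, the value $\varepsilon(z)$ is the integral of the form $\varepsilon(\zeta)\,d\lambda(\zeta)/2\pi i(\lambda(\zeta)-\lambda(z))$ over $\partial\mathbb A$. On each boundary circle $\lambda$ runs back and forth along a segment, so functions of $\lambda$ alone integrate to zero. By \eqref{eps} we may thus replace $\varepsilon$ by $\frac12\omega$, which equals $-\frac12s'(p)$ on both circles. This gives the formula. The formula shows that $\mathsf e$ is bounded near $S$.
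\end{proof}

For integers $\mu,\nu\geq1$ and $u\in\mathbb R$ put
\[
a_\mu(u)=\frac1{2\pi}\frac{\mu}{u^2+\mu^2/4},\qquad
G_{\mu\nu}=a_{|\mu-\nu|+1}+a_{|\mu-\nu|+3}+\cdots+a_{\mu+\nu-1},
\]
and $G_{0\nu}=0$. The function
\[
E_\mu(u)=2\pi(a_\mu*\sigma)(u)=\mathsf e(iu-\mu/2)-\mathsf e(iu+\mu/2)
\]
is bounded uniformly in $\mu$. By lemma \ref{cauchy} it is the energy of the string with rapidities $iu+j-\frac12(\mu+1)$, $1\leq j\leq\mu$. We write $g_\mu=y^\mu e^{-\beta E_\mu}$. The TBA equations are the system
\begin{equation}\label{TBA}
\log Y_\mu=\log g_\mu-\sum_{\nu\geq1}(G_{\mu-1,\nu}+G_{\mu+1,\nu})*\log(1+Y_\nu),\qquad\mu\geq1,
\end{equation}
for positive functions $Y_\mu$ on $\mathbb R$, and the associated pressure is
\begin{equation}\label{PB}
\mathcal P_B(\beta,y)=\sum_{\mu\geq1}\int_{\mathbb R}(a_\mu*\rho)(u)\log\bigl(1+Y_\mu(u)\bigr)\,du.
\end{equation}

It is convenient to rewrite \eqref{TBA}. Let $\mathcal X$ be the Banach space of uniformly bounded sequences $b=(b_\mu)_{\mu\geq1}$ of continuous functions on $\mathbb R$. Put $b_0=0$, $(Jb)_\mu=b_{\mu-1}+b_{\mu+1}$ and $K(u)=1/(2\cosh\pi u)$, so that $\int K=\frac12$. We shall repeatedly use the following fact.
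\begin{equation}\label{convex}
\text{If $D_\mu\geq0$ is bounded, $D_0=0$ and $2D_\mu\leq D_{\mu-1}+D_{\mu+1}$, then $D=0$.}
\end{equation}
For a sequence $\ell$ with $\sum\nu\|\ell_\nu\|_\infty<\infty$ put $(G\ell)_\mu=\sum_\nu G_{\mu\nu}*\ell_\nu$. The Fourier transforms of $a_\mu$ and $K$ are $e^{-\mu|k|/2}$ and $1/(2\cosh(k/2))$. It follows that $b=G\ell$ solves $b=K*(Jb+\ell)$, and by \eqref{convex} it is the only solution in $\mathcal X$.

Let $0<y<1$. A solution of \eqref{TBA} satisfies $Y_\mu\leq g_\mu$. So on putting $b=G\log(1+Y)$ and $Y=ge^{-Jb}$, the system \eqref{TBA} becomes equivalent to either of the following equations in $\mathcal X$:
\begin{equation}\label{b}
b=G\log(1+ge^{-Jb}),\qquad\qquad b=\Phi(b):=K*\log(e^{Jb}+g).
\end{equation}
Since $G_{1\nu}=a_\nu$, we have $\mathcal P_B=\int b_1\,d\rho$.

\begin{prop}\label{TBAprop}
For $\beta\in\mathbb R$ and $0<y<1$ the system \eqref{TBA} has exactly one solution, and $\mathcal P_B$ is real analytic in $(\beta,y)$. If $b'\in\mathcal X$ satisfies $b'\geq\Phi(b')$, then the solution of \eqref{b} satisfies $b\leq b'$.
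\end{prop}
\begin{proof}
The function $x\mapsto\log(e^x+g_\mu)$ is increasing with slope less than one. If $b\leq\Phi(b)$ and $b'\geq\Phi(b')$, then \eqref{convex} applies to $D_\mu=\sup(b_\mu-b'_\mu)_+$. This gives the last assertion and uniqueness. The iterates of $\Phi$ on $0$ increase. They stay below $b'=G\log(1+g)$, because $\Phi(b')\leq b'$. Their limit is a solution.

The map $b\mapsto b-G\log(1+ge^{-Jb})$ is real analytic in $b,\beta,y$. Its derivative in $b$ at the solution is $1+GwJ$, with $w=Y/(1+Y)\in(0,1)$. The equation $(1+GwJ)(f+\eta)=f$ is equivalent to
\[
\eta=K*\bigl((1-w)J\eta\bigr)-K*(wJf).
\]
The Neumann series for $\eta$ is dominated by $G(w|Jf|)$, and the solution is unique by \eqref{convex}. So the derivative is invertible, and the analytic implicit function theorem applies.
\end{proof}

We can now formulate the main result.

\begin{thm}\label{main}
For all $0<q<1$, $\beta\in\mathbb R$ and $0<y<1$ we have $\mathcal P(\beta,y)=\mathcal P_B(\beta,y)$.
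\end{thm}

The value at zero field is the limit $y\uparrow1$, and $y>1$ follows by reversing the spins. The theorem is proved in sections 5--9. At zero temperature it has the following consequence.

\begin{cor}\label{ground}
The ground state energy per site of the antiferromagnet $-H_L$ converges to $-\mathcal E$, where
\[
\mathcal E=\iint R(x-x')\,d\sigma(x)\,d\rho(x'),\qquad R(u)=\int_{\mathbb R}\frac{e^{iku}}{1+e^{|k|}}\,dk .
\]
\end{cor}
\begin{proof}
Fix $y\in(0,1)$ and let $\beta<0$. Taking Fourier transforms, we see that $\mathcal E=\int K*E_1\,d\rho$, that $K*(JE)_\mu=E_\mu$ for $\mu\geq2$, and that $K*E_2=E_1-2\pi K*\sigma\leq E_1$. The numbers $d_\mu=1+y+\cdots+y^\mu$ satisfy $d_\mu^2=d_{\mu-1}d_{\mu+1}+y^\mu$. Hence $b'_\mu=|\beta|K*E_\mu+\log d_\mu$ satisfies $\Phi(b')\leq b'$. On the other hand $b_1\geq K*\log g_1$. By theorem \ref{main},
\[
|\beta|\mathcal E+\tfrac12\log y\leq\mathcal P(\beta,y)\leq|\beta|\mathcal E+\log(1+y).
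\]
Now $\log\Tr(y^{\mathcal N}e^{-\beta H_L})$ differs from $|\beta|\,\|H_L\|$ by at most $L\log(2/y)$. Let $\beta\to-\infty$.
\end{proof}

\begin{rem}
For small $q$ one finds
\[
\mathcal E=2q\log2+\bigl(12\log2-\tfrac92\zeta(3)\bigr)q^2+\mathcal O(q^3).
\]
The first term is Hulth\'en's energy for the Heisenberg chain. The second agrees with the known second neighbour correlation in that chain, which is the test made in \cite{DI}.
\end{rem}

\section{The inversion formula.}

Put $W(z)=\prod_{a<b}(1-\lambda_{ab}^2)^{-1}$. By the choice of $r$ it is holomorphic near the torus $|z_a|=r$. For the nearest neighbour chain, formulas of the following type are found in \cite{TW} and \cite{BCPS}.

\begin{prop}\label{inversion}
For subsets $n,m\subset\mathbb Z$ with $M$ elements,
\[
\Gamma(n,m):=\frac1{M!}\oint_{|z_a|=r}\Psi_z(n)\Psi_{1/z}(m)W(z)\prod_a\frac{dz_a}{2\pi iz_a}=\delta_{n,m}.
\]
\end{prop}
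\begin{proof}
We first show that the dual $q$-difference operator is symmetric. Put $f(z)=\Psi_z(n)$ and $f^*(z)=\Psi_{1/z}(m)$. Let $D$ be the operator in \eqref{duality}, and let $D^*$ be its image under $z\mapsto1/z$. Then $Df=(\sum q^{-n_a})f$ and $D^*f^*=(\sum q^{-m_a})f^*$. The term $a=1$ of $(Df)f^*W$ is
\[
\Xi(z)=f(z_1/q,z_2,\ldots)\,f^*(z)\,W(z_2,\ldots,z_M)\prod_{b\geq2}\frac{-1}{\lambda_{1b}(\lambda_{1b}+1)},
\]
and the term $a=1$ of $f(D^*f^*)W$ is $\Xi(qz_1,z_2,\ldots)$. We claim that these have the same integral.

Fix distinct $z_2,\ldots,z_M$ on the circle of radius $r$, and consider $\Xi$ on $qr\leq|z_1|\leq r$. It is regular at $z_1=1$, by lemma \ref{chi}(i). By lemma \ref{conformal} the denominator vanishes only at $z_1=z_b$, $qz_b$ and $qz_b'$, each time to first order. The first two zeros are cancelled by the antisymmetry of $f^*$ and of $f$. The residue of $\Xi\,dz_1/z_1$ at $z_1=qz_2'$, multiplied by $dz_2/z_2=d\lambda_2/\omega(z_2)$, is
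\begin{equation}\label{res}
\frac{f(z_2',z_2,\ldots)\,f^*(qz_2',z_2,\ldots)}{\omega(z_2)\,\omega(z_2')}\;W(z_2,\ldots,z_M)\prod_{c\geq3}\frac1{\lambda_{2c}(1-\lambda_{2c})}\;d\lambda_2 .
\end{equation}
Both factors in the numerator change sign under $z_2\mapsto z_2'$. For $f$ this is antisymmetry, and for $f^*$ it is antisymmetry combined with \eqref{glue}. In particular both vanish at the zeros of $\omega$. So the first quotient in \eqref{res} is holomorphic on $\mathbb U$ and invariant under the involution. It is therefore a holomorphic function of $\lambda_2$ on the whole strip $0<\Re\lambda_2<1$, the slit included. It vanishes at $\lambda_2=\lambda_c$, again by antisymmetry. Thus \eqref{res} is holomorphic on and inside the contour of $\lambda_2$, and its integral is zero. The same holds for the other residues, which proves the claim.

The other values of $a$ are treated in the same way, and we conclude that
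\[
\Bigl(\sum_aq^{-n_a}-\sum_aq^{-m_a}\Bigr)\Gamma(n,m)=0.
\]
So $\Gamma$ is diagonal if $q$ is transcendental, and by continuity for every $q$.

By proposition \ref{eigen} and $E(z)=E(1/z)$, the matrix $\Gamma$ commutes with the symmetric matrix $H$. Any two subsets are connected by a sequence of hops with nonzero amplitude, so $\Gamma(n,n)$ is constant. We evaluate it by letting all $n_{a+1}-n_a$ tend to infinity. By lemma \ref{chi}(iii), $\chi(\tau n,\lambda)$ tends to $\prod_{a<b}(\lambda_{ab}+1)$. In the double sum over permutations each of the $M!$ diagonal terms then contributes one. The other terms tend to zero by the Riemann-Lebesgue lemma.
\end{proof}

\section{The trace on a long ring.}

Let $H_L^\circ$ be the Hamiltonian on $\mathbb Z/L\mathbb Z$ in which two sites at distance $d<L/2$ are coupled by $h(d)(1-P)$. It differs from $H_L$ by an operator of bounded norm. Let $Z_M(L)$ be the trace of $e^{-\beta H_L^\circ}$ on the $M$-magnon sector. In this section $M$ and $\beta$ are fixed and $L\to\infty$. We write $\approx$ for equality up to $\mathcal O(e^{-cL})$ for some $c>0$. Such errors absorb powers of $L$.

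We consider the twisted Bethe equations
\begin{equation}\label{bethe}
(z_a/r)^L=\prod_{b\neq a}\frac{\lambda_{ab}+1}{\lambda_{ab}-1},\qquad 1\leq a\leq M.
\end{equation}
Write $z_a=re^{ip_a}$ and $\vartheta(x)=\log\frac{1+x}{1-x}$. The functions
\[
\Theta_a(p)=p_a+\frac iL\sum_b\vartheta(\lambda_{ab})
\]
are holomorphic in a tube around $\mathbb R^M$ which does not depend on $L$. There $\Theta(p)-p$ is periodic and $\mathcal O(1/L)$. So for large $L$ the map $\Theta$ has a holomorphic inverse on a smaller fixed tube, and this inverse commutes with permutations.

Let $\mathcal I=(\mathbb Z+\frac{M-1}2)/L\mathbb Z$. For $I\in\mathcal I^M$ the point $p=\Theta^{-1}(2\pi I/L)$ gives a solution $z(I)$ of \eqref{bethe} with $\Im p=\mathcal O(1/L)$. Equal entries of $I$ give equal entries of $z(I)$.

\begin{prop}\label{trace}
We have $Z_M(L)\approx\sum_Ie^{-\beta E(z(I))}$, where $I$ runs over the subsets of $\mathcal I$ with $M$ elements.
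\end{prop}
\begin{proof}
Let $H^{(\varrho)}$ be the $M$-magnon part of $H_L^\circ$, with the amplitude of a hop by $d$ multiplied by $\varrho^d$. Fix $r_1$ with $r<r_1<q^{-1}$. Then $H^{(\varrho)}$ is bounded uniformly in $L$ on $r_1^{-1}\leq|\varrho|\leq r_1$. Multiplying $\varrho$ by $e^{2\pi i/L}$ conjugates it by a diagonal matrix, so $\Tr e^{-\beta H^{(\varrho)}}$ is a Laurent series in $\varrho^L$. Cauchy's estimates give $\Tr e^{-\beta H^{(r)}}\approx Z_M(L)$.

We next construct approximate eigenvectors of $H^{(r)}$. Let $z=z(I)$, and put $u_z(n)=r^{-|n|}\Psi_z(n)$ and $u^*_z(n)=r^{|n|}\Psi_{1/z}(n)$. By \eqref{bethe} both are invariant under translation of $n$ by $L$. Call $n\subset\mathbb Z$ a good lift of $A\subset\mathbb Z/L\mathbb Z$ if it maps bijectively onto $A$ and has diameter at most $L-L/2M$. On good lifts $u_z$ and $u^*_z$ are uniformly bounded.

Up to translation by multiples of $L$, two different good lifts of $A$ have the form $(n^1,n^2)$ and $(n^1+L,n^2)$. In the first $n^1$ lies to the left of $n^2$ and in the second to the right, both times at distance at least $L/2M$. Consider a term of $\Psi_z$ in which the $z_a$ with $a\in B$ are attached to $n^1$. By lemma \ref{chi}(iii), passing from the first lift to the second multiplies the main part of that term of $u_z$ by
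\[
\prod_{a\in B}(z_a/r)^L\prod_{a\in B,\ b\notin B}\frac{\lambda_{ab}-1}{\lambda_{ab}+1},
\]
which is one by \eqref{bethe}. So up to exponentially small errors $u_z(A)$ is well defined, and likewise $u_z^*(A)$.

Every $A$ has a lift of diameter at most $L-L/M$. A hop of length at most $L/2M$ keeps this lift good, and it is allowed on the ring exactly when it is allowed on the line. Longer hops contribute exponentially little in both cases, since $qr<1$. So proposition \ref{eigen} gives
\begin{equation}\label{quasi}
H^{(r)}u_z\approx E(z)u_z .
\end{equation}

It remains to see that these vectors form a well conditioned basis. Any two subsets $A,A'$ have lifts $n,m$ in a common interval of length at most $L-L/2M$. Put
\[
F(\xi)=\frac{u_z(n)u_z^*(m)W(z)}{\det\Theta'(p)},\qquad p=\Theta^{-1}(\xi).
\]
This function is periodic and holomorphic in a fixed tube. It is bounded there by $C\exp\bigl((L-L/2M)\sum_a|\Im\xi_a|\bigr)$. Hence the sum of the absolute values of its Fourier coefficients at the nonzero points of $L\mathbb Z^M$ is exponentially small. By Poisson summation, the change of variables $\xi=\Theta(p)$, Cauchy's theorem and proposition \ref{inversion},
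\[
L^{-M}\sum_{I\in\mathcal I^M}F(2\pi I/L)\approx\int_{[0,2\pi]^M}F(\xi)\frac{d\xi}{(2\pi)^M}=M!\,\delta_{A,A'}.
\]
The summand is symmetric in $I$ and vanishes if two entries coincide. So the matrix $U=(u_{z(I)}(A))$, indexed by subsets $A$ and $I$, satisfies $UU'\approx1$ for a matrix $U'$ with bounded entries. Both are square matrices of size $\binom LM$. Hence $U$ is invertible, and $\|U^{-1}\|$ is at most a power of $L$. By \eqref{quasi}, $U^{-1}H^{(r)}U$ is exponentially close to the diagonal matrix with entries $E(z(I))$. The proposition follows.
\end{proof}

\section{The integral equation.}

We use the coordinate $v=\lambda(z)-\frac12$. Let $\gamma$ be the image of $|z|=r$, oriented counterclockwise. It surrounds $S$ and lies in $|\Re v|<\frac14$. On it $\varepsilon=\mathsf e(v)-\mathsf e(v+1)$. Consider the equation
\begin{equation}\label{NLIE}
t(v)=\log\bigl(1+ye^{-\beta\varepsilon}e^{\varphi(v+1)-\varphi(v-1)}\bigr),\qquad
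\varphi(v)=\oint_\gamma\frac{t(\tilde v)}{v-\tilde v}\frac{d\tilde v}{2\pi i},
\end{equation}
for a continuous function $t$ on $\gamma$, with $\varphi$ defined outside $\gamma$. For fixed $\beta$ and small $|y|$ it is a contraction on the unit ball of $C(\gamma)$. Its solution is holomorphic in $y$ and is $\mathcal O(y)$. Put
\[
\mathcal P_0(\beta,y)=\oint_{|z|=r}t\bigl(\lambda(z)-\tfrac12\bigr)\frac{dz}{2\pi iz}.
\]
The following proof uses the tree expansion of Kostov, Serban and Vu \cite{KSV}.

\begin{prop}\label{trees}
Each Taylor coefficient at $y=0$ of $L^{-1}\log\Tr(y^{\mathcal N}e^{-\beta H_L^\circ})$ converges to the corresponding coefficient of $\mathcal P_0$.
\end{prop}
\begin{proof}
By Newton's identities, the sum of a symmetric function $F$ on $\mathcal I^M$ over the subsets of $\mathcal I$ equals
\[
\sum_{\ell\geq1}\frac1{\ell!}\sum_{m_1+\cdots+m_\ell=M}\ \prod_j\frac{(-1)^{m_j-1}}{m_j}\sum_{I\in\mathcal I^\ell}F(I_1^{m_1},\ldots,I_\ell^{m_\ell}),
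\]
where $m_j\geq1$ and $I_j^{m_j}$ denotes $m_j$ repetitions of $I_j$. We apply this to proposition \ref{trace}. For such a tuple the Bethe equations reduce to
\[
\Theta^m_j(p):=p_j+\frac iL\sum_km_k\vartheta(\lambda_{jk})=\frac{2\pi I_j}L,\qquad1\leq j\leq\ell.
\]
Poisson summation as in section 6 shows that the innermost sum is
\[
\approx\int_{[0,2\pi]^\ell}\det\Bigl(L\frac{\partial\Theta_j^m}{\partial p_k}\Bigr)\prod_je^{-\beta m_j\varepsilon(z_j)}\frac{dp_j}{2\pi}.
\]
Put $\kappa(x)=-\vartheta'(x)=\frac1{x-1}-\frac1{x+1}$. The matrix has off-diagonal entries $-m_k\kappa(\lambda_{jk})\omega(z_k)$ and diagonal entries $L+\omega(z_j)\sum_{k\neq j}m_k\kappa(\lambda_{jk})$. After multiplying row $j$ by $m_j$ and dividing column $k$ by $\omega(z_k)$, it is a weighted graph Laplacian plus a diagonal matrix. By the matrix-forest theorem the determinant is a sum over the rooted forests on $\{1,\ldots,\ell\}$. Each root has weight $L$, and an edge from a parent $j$ to a child $k$ has weight $m_j\kappa(\lambda_{jk})\omega(z_k)$.

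The generating series of the forests is the exponential of that of the trees. Let $t$ be the series of the rooted trees in which the momentum of the root is not integrated. Removing the root gives
\[
t=\sum_{m\geq1}\frac{(-1)^{m-1}}m\bigl(ye^{-\beta\varepsilon}\bigr)^m\exp\Bigl(m\int_0^{2\pi}\kappa(\lambda-\tilde\lambda)\,t(\tilde v)\,\omega(\tilde z)\frac{d\tilde p}{2\pi}\Bigr).
\]
Here $\omega(\tilde z)\,d\tilde p/2\pi=d\tilde v/2\pi i$, and $\tilde v$ runs clockwise along $\gamma$. So the integral is $\varphi(v+1)-\varphi(v-1)$, and $t$ is the Taylor series of the solution of \eqref{NLIE}. We conclude that $Z_M(L)\approx$ the coefficient of $y^M$ in $e^{L\mathcal P_0}$, for every $M$. Taking formal logarithms proves the assertion.
\end{proof}

We pass from \eqref{NLIE} to \eqref{TBA} by a fusion argument, modelled on the one used for the Heisenberg chain in \cite{TSK}.

\begin{prop}\label{fusion}
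For real $\beta$ and sufficiently small $y>0$ we have $\mathcal P_0=\mathcal P_B$.
\end{prop}
\begin{proof}
The right hand side of \eqref{NLIE} extends $t$ holomorphically to the strip $|\Re v|<\frac12$ minus $S$, where it is uniformly $\mathcal O(y)$. By Cauchy's formula $\varphi$ extends to $\mathbb C\setminus S$, and $\tilde\varphi=t-\varphi$ is holomorphic across $S$. Both are uniformly $\mathcal O(y)$. Put $Q=e^\varphi$ and $F=e^{-\beta\mathsf e}$. By lemma \ref{cauchy}, $F$ and $1/F$ are bounded on $\mathbb C\setminus S$. Equation \eqref{NLIE} reads
\begin{equation}\label{TQ}
\frac1{Q(v)}\Bigl(1+y\frac{F(v)Q(v+1)}{F(v+1)Q(v-1)}\Bigr)=e^{\tilde\varphi(v)}.
\end{equation}
For $\mu\geq0$ put $v_j=v+j-\frac12(\mu+1)$ and
\[
T_\mu(v)=\frac{Q(v_0)Q(v_{\mu+1})}{F(v_{\mu+1})}\sum_{k=0}^\mu y^{\mu-k}\frac{F(v_{k+1})}{Q(v_k)Q(v_{k+1})}.
\]
Then $T_0=1$, and $T_\mu=1+\mathcal O(y)$ uniformly in $\mu$ and $v$. If $v_k\in S$ with $1\leq k\leq\mu$, only the terms $k-1$ and $k$ of the sum are singular. By \eqref{TQ} they add up to $y^{\mu-k}F(v_{k+1})e^{\tilde\varphi(v_k)}/Q(v_{k+1})$, which is regular. So $T_\mu$ is holomorphic on $|\Re v|<\frac12(\mu+1)$.

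For any sequence $c_k$ we have $\sum_0^\mu c_k\sum_1^{\mu+1}c_k-\sum_0^{\mu+1}c_k\sum_1^\mu c_k=c_0c_{\mu+1}$. Applied to the sums above, this gives for $\mu\geq1$
\[
T_\mu(v+\tfrac12)T_\mu(v-\tfrac12)=T_{\mu-1}(v)T_{\mu+1}(v)+y^\mu\frac{F(v-\mu/2)}{F(v+\mu/2)}.
\]
At $v=iu$ the last term is $g_\mu(u)$. If $f$ is bounded and holomorphic on $|\Re v|<1$, then by the residue theorem $f(iu)$ is the convolution of $K$ with $f(iu+\frac12)+f(iu-\frac12)$. Hence $b_\mu(u)=\log T_\mu(iu)$ is a complex solution of \eqref{b} of norm $\mathcal O(y)$. For small $y$ the first equation in \eqref{b} is a contraction on the complex unit ball of $\mathcal X$, and this ball contains the real solution. So the two solutions agree.

Finally we insert $t=\varphi+\tilde\varphi$ in the definition of $\mathcal P_0$. In the term with $\tilde\varphi$ we move the circle to $|z|=q^{-1/2}$. In the term with $\varphi$ we move it to $|z|=q^{1/2}$, using that $\varphi$ is regular at infinity. By \eqref{s} and \eqref{TQ},
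\[
\mathcal P_0=\int\bigl(\tilde\varphi(ix)+\varphi(ix-1)\bigr)d\rho(x)=\int\log T_1(ix)\,d\rho(x)=\mathcal P_B.\qedhere
\]
\end{proof}

\section{Analyticity of the pressure.}

In this section we put $y=e^{-B}$ and $\xi=(\beta,B)$.

\begin{prop}\label{analytic}
The pressure is real analytic on every line in the real $\xi$-plane.
\end{prop}

We use a transfer operator in the spirit of Ruelle \cite{R} and Araki \cite{A}. We let it act on imaginary time correlation functions, so that H\"older's inequality takes the place of locality estimates for the imaginary time evolution.

Let $\Sigma_j^\alpha$ be the Pauli matrices at site $j$, so that $1-P_{jk}=\frac12-\frac12\sum_\alpha\Sigma_j^\alpha\Sigma_k^\alpha$. For a block of $n$ sites carrying parameters $\xi_1,\ldots,\xi_n$ put
\[
\mathcal K=\sum_{j<k}\tfrac12\beta_kh(k-j)\sum_\alpha\Sigma_j^\alpha\Sigma_k^\alpha-\sum_kB_k\mathcal N_k,\qquad Z(\xi_1,\ldots,\xi_n)=\Tr e^{\mathcal K},
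\]
where $\mathcal N_k$ is the magnon number at site $k$. Write $Z_n(\xi)$ if all parameters equal $\xi$. As in section 2, locally uniformly in real $\xi,\xi'$,
\begin{equation}\label{surface}
Z_n(\xi)\asymp\Lambda(\xi)^n,\qquad Z(\underbrace{\xi',\ldots,\xi'}_m,\underbrace{\xi,\ldots,\xi}_n)\asymp\Lambda(\xi')^m\Lambda(\xi)^n,
\end{equation}
with constants independent of $m$ and $n$. Here $\log\Lambda=\mathcal P+\frac12\beta\sum_{k\geq1}h(k)$. It suffices to show that $\Lambda$ is analytic on lines.

A word $\mathbf w$ is a finite, possibly empty, sequence of insertions $(t_i,j_i,\alpha_i)$ with $0<t_1<\cdots<t_d<1$, $j_i\geq1$ and $\alpha_i\in\{1,2,3\}$. The number $j_i$ labels a site, counted from the right end. Let $\mathcal B$ be the Banach space of Borel functions on words with norm
\[
\|F\|=\sup_{\mathbf w}\frac{|F(\mathbf w)|}{\mathrm{wt}(\mathbf w)},\qquad\mathrm{wt}(\mathbf w)=\prod_i2q^{-j_i/2}.
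\]
If all $j_i\leq n$, let $\langle\mathbf w\rangle=\Tr(e^{t_1\mathcal K}\Sigma_{(1)}e^{(t_2-t_1)\mathcal K}\cdots\Sigma_{(d)}e^{(1-t_d)\mathcal K})$, where $\Sigma_{(i)}$ is the Pauli matrix specified by $(j_i,\alpha_i)$. For real parameters, H\"older's inequality for Schatten norms gives $|\langle\mathbf w\rangle|\leq\Tr e^{\mathcal K}$.

We define an operator which attaches the block to the right of an existing chain. Split a word into $\mathbf w^{\rm new}$, the insertions with $j_i\leq n$, and $\mathbf w^{\rm old}$, the other insertions with $j_i$ lowered by $n$. A link $(t,\alpha,k,j)$ joins the $k$th site of the block, counted from the left, to the $j$th old site. Its weight is $\frac12\beta_kh(k+j-1)$, and it produces an insertion with time $t$ and index $\alpha$ at both of its ends. Put
\[
(\mathcal L_{\xi_1,\ldots,\xi_n}F)(\mathbf w)=\int_{\mathbf l}\mathrm{weight}(\mathbf l)\,\langle\mathbf w^{\rm new}\cup\mathbf l^{\rm new}\rangle\,F(\mathbf w^{\rm old}\cup\mathbf l^{\rm old}).
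\]
Here $\mathbf l$ runs over the finite sequences of links with increasing times. The times are integrated, the labels are summed, and the weights of the links are multiplied. Since $\sum_{k,j}h(k+j-1)q^{-j/2}<\infty$, for real parameters in a compact set
\begin{equation}\label{bound}
|(\mathcal L_{\xi_1,\ldots,\xi_n}F)(\mathbf w)|\leq C\,Z(\xi_1,\ldots,\xi_n)\,\|F\|\,\mathrm{wt}(\mathbf w^{\rm old}),
\end{equation}
with $C$ independent of $n$. For $n=1$ a similar bound holds for complex parameters, so $\mathcal L_\xi$ is an entire function of $\xi\in\mathbb C^2$ in operator norm.

The Dyson expansion of $e^{t\mathcal K}$ in the couplings between different sites of the block gives $\mathcal L_{\xi_1,\ldots,\xi_n}=\mathcal L_{\xi_n}\cdots\mathcal L_{\xi_1}$. If $\Omega$ is the indicator function of the empty word, then
\begin{equation}\label{Zformula}
Z(\xi_1,\ldots,\xi_n)=(\mathcal L_{\xi_n}\cdots\mathcal L_{\xi_1}\Omega)(\emptyset).
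\end{equation}

\begin{lem}\label{projection}
For real $\xi$ the number $\Lambda(\xi)$ is an isolated eigenvalue of $\mathcal L_\xi$ of finite algebraic multiplicity. Its spectral projection $\Pi(\xi)$ satisfies $\|\Pi(\xi)\|\leq C$ and $\|\Pi(\xi)\Pi(\xi')\|\geq c>0$ for $\xi,\xi'$ in a compact set.
\end{lem}
\begin{proof}
By \eqref{surface} and \eqref{bound}, the powers of $\mathcal L_\xi/\Lambda$ are bounded. Write $\mathcal L_\xi^n=A_n+B_n$, where $A_nF$ is the restriction of $\mathcal L_\xi^nF$ to the words without old insertions. An old insertion gains a factor $q^{n/2}$ in \eqref{bound}, so $\|B_n\|\leq Cq^{n/2}\Lambda^n$.

The operator $A_n$ is compact. Indeed, by \eqref{bound} the words of length greater than $d$ contribute at most $C2^{-d}\Lambda^n$ to its norm. For shorter words there are finitely many labels. For fixed labels, $A_nF$ is Lipschitz in the ordered times, uniformly for $\|F\|\leq1$. This is because these times do not enter $F$, and the trace is Lipschitz in them except when one of them crosses the time of a link, which is integrated over. The Arzel\`a-Ascoli theorem now applies.

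So the essential spectral radius of $\mathcal L_\xi$ is at most $q^{1/2}\Lambda$. The spectrum on the circle of radius $\Lambda$ thus consists of finitely many eigenvalues of finite multiplicity, and they are semisimple because the powers are bounded. Hence the Ces\`aro means of $(\mathcal L_\xi/\Lambda)^n$ converge in norm to the spectral projection $\Pi(\xi)$ at $\Lambda$, and $\|\Pi(\xi)\|\leq C$. By \eqref{surface} and \eqref{Zformula}, $(\Pi(\xi)\Pi(\xi')\Omega)(\emptyset)\geq c>0$. In particular $\Pi(\xi)\neq0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{analytic}]
Parametrize the line by $x$, and consider the point $x=0$. We use analytic perturbation theory \cite[II.1 and VII.1.3]{Ka}. On a small punctured disc, the eigenvalues of $\mathcal L_{\xi(x)}$ near $\Lambda(0)$ form finitely many branches which do not meet. These eigenvalues and their spectral projections are given by Puiseux series, with at most finitely many negative powers.

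Since $\Lambda$ is continuous, it follows one branch for $x>0$ and one branch for $x<0$. Since $\Pi$ is bounded on the real axis, the two corresponding series for the projections have no negative powers. Let $\Pi_+$ and $\Pi_-$ be their constant terms. By lemma \ref{projection}, $\Pi_+\Pi_-\neq0$.

Continue the branch for $x>0$ to $x<0$ through the upper half disc. Its projection still tends to $\Pi_+$ as $x\to0$. If the continued eigenvalue differed from $\Lambda(x)$, then the product of its projection with $\Pi(x)$ would vanish, and in the limit $\Pi_+\Pi_-=0$. So the continuation is $\Lambda(x)$. The same holds for the lower half disc. Thus $\Lambda$ extends to a single valued and bounded holomorphic function on the punctured disc, and it is analytic at $0$.
\end{proof}

\section{Completion of the proof of theorem \ref{main}.}

We first show that the Taylor coefficients in proposition \ref{trees} are those of the pressure when $\beta$ is small. This is the usual high temperature expansion.

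For a set $\mathcal G$ of bonds of the ring let $H_{\mathcal G}$ be the corresponding part of $H_L^\circ$, and put $f_{\mathcal G}=\sum_{\mathcal G'\subset\mathcal G}(-1)^{|\mathcal G\setminus\mathcal G'|}e^{-\beta H_{\mathcal G'}}$. Then $e^{-\beta H_L^\circ}=\sum_{\mathcal G}f_{\mathcal G}$. The operator $f_{\mathcal G}$ is the tensor product of the operators for the connected components of $\mathcal G$. Expanding the exponentials gives $\|f_{\mathcal G}\|\leq\prod_{e\in\mathcal G}(e^{2|\beta|h_e}-1)$, where $h_e$ is the coupling on the bond $e$.

For $|y|\leq\frac12$, the functional $(1+y)^{-L}\Tr(y^{\mathcal N}\,\cdot\,)$ is a product of one-site functionals of norm at most $3$. So $(1+y)^{-L}\Tr(y^{\mathcal N}e^{-\beta H_L^\circ})$ is the partition function of a gas of connected graphs with disjoint vertex sets. A graph with $k$ vertices has activity at most $3^k\prod_e(e^{2|\beta|h_e}-1)$ in absolute value. Since $\sum h(k)<\infty$, there is a $\beta_0>0$, independent of $L$, such that for $|\beta|\leq\beta_0$ these bounds, multiplied by $e^k$ and summed over the graphs through any given site, add up to at most one. By the theorem of Koteck\'y and Preiss \cite{KP}, the partition function then has no zeros, and its logarithm is $\mathcal O(L)$.

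So for $|\beta|\leq\beta_0$ the functions $L^{-1}\log\Tr(y^{\mathcal N}e^{-\beta H_L^\circ})$ are holomorphic and uniformly bounded on $|y|<\frac12$. On $(0,\frac12)$ they converge to $\mathcal P$. By Vitali's theorem and propositions \ref{trees} and \ref{fusion},
\[
\mathcal P(\beta,y)=\mathcal P_0(\beta,y)=\mathcal P_B(\beta,y)
\]
for $|\beta|\leq\beta_0$ and sufficiently small $y>0$.

By propositions \ref{TBAprop} and \ref{analytic}, both $\mathcal P$ and $\mathcal P_B$ are real analytic in $y\in(0,1)$ for fixed $\beta$, and in $\beta\in\mathbb R$ for fixed $y$. Continuation in $y$ extends the identity to $|\beta|\leq\beta_0$ and $0<y<1$. Continuation in $\beta$ then extends it to all real $\beta$, and theorem \ref{main} is proved.

\end{document}
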